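\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\smallskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\large\bf SECOND-ORDER ACCURACY OF GAUSSIAN AND BOOTSTRAP}
\vspace{2pt}
\centerline{\large\bf APPROXIMATIONS FOR THE OPERATOR NORM}
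\vspace{.5cm}

\begin{quotation}
\small\noindent {\it Abstract:}
We study the operator norm of a normalized sum of $n$ independent random operators on a Hilbert space of large or infinite dimension. The main example is the estimation error of a sample covariance operator. Under moment, decay and nondegeneracy conditions, the law of this norm is within $n^{-1+\epsilon}$ of its Gaussian counterpart in Kolmogorov distance, for every $\epsilon>0$. No density or Cram\'er condition is required, and the exponent $-1$ cannot be improved for general sums. We deduce that bootstrap confidence balls in operator norm have coverage error $\mathcal O(n^{-1+\epsilon})$. For covariance operators with eigenvalues of order $j^{-2\beta}$ these rates hold for all $\beta>1/2$, whereas the rates available so far are slower than $n^{-1/2}$ and vanish as $\beta$ approaches $1/2$.
\end{quotation}

\head{1. Introduction}

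A confidence ball in operator norm for a covariance operator $\Sigma$ gives simultaneous intervals for the variances of all projections of the data and for all eigenvalues of $\Sigma$. Its radius is a quantile of $T_n=\sqrt n\,\|\widehat\Sigma-\Sigma\|$, where $\widehat\Sigma$ is the sample covariance. The limit law of $T_n$ follows from the work of Dauxois, Pousse and Romain (1982), and its order of magnitude is known in great generality (Koltchinskii and Lounici, 2017). The limit depends on all fourth moments of the data, so in practice the quantile is computed by a bootstrap. We ask how accurate the resulting ball is.

For the norm of a Hilbert space, the accuracy of Gaussian approximation is well understood. G\"otze (1979) obtained the rate $n^{-1+\epsilon}$ when the covariance has enough nonzero eigenvalues, and Bentkus and G\"otze (1997) obtained $n^{-1}$. These rates hold even for lattice variables. Chakraborty and Das (2026) treat Hilbert norms of $U$-statistics, including covariance estimators. Bounds and expansions for other norms and functionals are available under differentiability assumptions (G\"otze, 1986, 1989). Some structure is needed, since Rhee and Talagrand (1984) showed that convergence can be arbitrarily slow for a norm equivalent to a Hilbert norm. In fixed dimension and under Cram\'er's condition, symmetric bootstrap intervals have coverage error $\mathcal O(n^{-1})$ (Hall, 1992).

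The operator norm is neither quadratic nor differentiable, and the known rates are much slower. For data in $\R^p$, Han, Xu and Zhou (2018) bound the Kolmogorov distance between the law of $T_n$ and its bootstrap estimate by $p^{9/8}n^{-1/8}$, up to logarithms. When the eigenvalues of $\Sigma$ are of order $j^{-2\beta}$ with $\beta>1/2$, Lopes, Erichson and Mahoney (2023) obtain the dimension-free rate $n^{-(\beta-1/2)/(6\beta+4)}$, again up to logarithms. Lopes (2022) improves this to $n^{-(\beta-1/2)/(2\beta+4+\epsilon)}$ and leaves the optimal rate as an open problem. For Brownian motion his exponent is about $1/12$. Related bounds for eigenvalues and spectral projectors are due to Yao and Lopes (2021) and Jirak and Wahl (2022).

We show that the operator norm behaves like the Hilbert norm, up to a factor $n^\epsilon$. For a broad class of sums of random operators, Gaussian approximation holds at the rate $n^{-1+\epsilon}$, and bootstrap confidence balls have coverage error of the same order. The class contains the model of Lopes (2022) for every $\beta>1/2$, provided that the dimension is infinite or grows like a power of $n$. For the Kolmogorov distance of the bootstrap that he considers, the proof gives $n^{-1/2+\epsilon}$ along the way. We know of no earlier bound smaller than $n^{-1/2}$ for the operator norm in infinite dimension.

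Section 2 describes the setting and Section 3 states the Gaussian approximation. Section 4 applies it to the bootstrap and to covariance operators. Section 5 lists what remains open. The two appendices contain the proofs.

\head{2. Model and assumptions}

Let $\HH$ be a real separable Hilbert space with orthonormal basis $(e_j)$, and let $P_d$ be the projection onto the span of $e_1,\ldots,e_d$. Let $\Sy$ be the space of self-adjoint Hilbert--Schmidt operators on $\HH$, with inner product $\langle u,v\rangle=\tr(uv)$ and norm $|\cdot|$. The symbol $\|\cdot\|$ denotes operator norms and the norm of $\HH$.

Let $\xi_1,\ldots,\xi_n$ be independent copies of a centered random element $\xi$ of $\Sy$, with covariance operator $\cC$ acting on $\Sy$. Let $G$ be a centered Gaussian element of $\Sy$ with covariance $\cC$, and put
\[
T_n=\Big\|n^{-1/2}\sum_{i=1}^n\xi_i\Big\|,\qquad F(y)=\P(\|G\|\le y).
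\]
The space and the law of $\xi$ may change with $n$. We assume that there are positive constants $c_0,a_1,\ldots,a_4$, not depending on $n$, such that:
\begin{itemize}
\item[(A.1)] $(\E|\xi|^p)^{1/p}\le c_0\,p^{a_1}$ for all $p\ge2$.
\item[(A.2)] $\E|(I-P_d)\xi|^2\le c_0\,d^{-a_2}$ for all $d\ge1$.
\item[(A.3)] $\var\langle u,\xi\rangle\ge c_0^{-1}d^{-a_3}|P_duP_d|^2$ for all $u\in\Sy$ and all integers $1\le d\le\dim\HH$.
\item[(A.4)] $n^{a_4}\le\dim\HH\le\infty$.
\end{itemize}
Condition (A.1) allows tails heavier than exponential. By (A.2), $\xi$ is concentrated near the first coordinates, and by (A.3) it fluctuates in every direction of each leading block. Only (A.1) involves more than the covariance of $\xi$.

\head{3. Gaussian approximation}

\begin{theorem}\label{th1}
Assume (A.1)--(A.4) and let $\epsilon>0$. There is a constant $C_\epsilon$, depending only on $\epsilon,c_0,a_1,\ldots,a_4$, such that
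\[
\sup_{y\in\R}\big|\P(T_n\le y)-F(y)\big|\le C_\epsilon\,n^{-1+\epsilon}.
\]
\end{theorem}

\noindent{\it Remarks.}
\begin{enumerate}
\item {\it Sharpness of the exponent.} Take $\xi=\sqrt2\,BG$, where $B$ is Bernoulli$(1/2)$ and independent of $G$. Then $T_n$ has the law of $\sqrt V\|G\|$, where $V\in[0,2]$ is independent of $G$, with mean $1$ and variance $1/n$. Since $\sqrt v\le1+(v-1)/2-(v-1)^2/12$ on $[0,2]$,
\[
\int_0^\infty\big(\P(T_n\le y)-F(y)\big)\,dy=(1-\E\sqrt V)\,\E\|G\|\ge\frac{\E\|G\|}{12n}.
\]
By Gaussian concentration, the values of $y$ above a suitable multiple of $\sqrt{\log n}$ contribute $\mathcal O(n^{-2})$. The distance in Theorem 1 is therefore at least a constant times $n^{-1}(\log n)^{-1/2}$.

\item {\it Dimension.} If $\HH=\R$ and $\xi$ is a random sign, then $T_n$ has atoms of order $n^{-1/2}$. Some condition like (A.4) is thus necessary. The proof only requires the dimension to exceed a fixed power of $\log n$, which depends on $\epsilon$.

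\item {\it Off-diagonal entries.} If $\xi$ is diagonal with independent entries $\pm1/j$, then $T_n$ again has atoms of order $n^{-1/2}$, although $\HH$ is infinite-dimensional. This example violates only (A.3). The gain over $n^{-1/2}$ comes from the off-diagonal entries, which perturb the extreme eigenvalues by a quadratic form of high rank.

\item {\it Discrete laws.} The entries of $\xi$ may all be lattice variables. This also allows us to apply the result to the empirical distribution of the sample.
\end{enumerate}

\head{4. Applications}
\noindent{\bf 4.1 Bootstrap confidence balls}\smallskip

Let $\bar\xi=n^{-1}\sum_i\xi_i$. Efron's bootstrap and the Gaussian multiplier bootstrap use, respectively,
\[
T_n^*=\Big\|n^{-1/2}\sum_{i=1}^n(\xi_i^*-\bar\xi)\Big\|
\qquad\text{and}\qquad
T_n^*=\Big\|n^{-1/2}\sum_{i=1}^ng_i(\xi_i-\bar\xi)\Big\|,
\]
where the $\xi_i^*$ are drawn with replacement from the sample and the $g_i$ are independent $N(0,1)$ variables. In either case let $F^*$ be the distribution function of $T_n^*$ given the sample, and let $q^*=\inf\{y:F^*(y)\ge1-\alpha\}$. Neither method requires the mean of the observed operators to be known.

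\begin{theorem}\label{th2}
Assume (A.1)--(A.4), and let $\epsilon>0$ and $\alpha\in(0,1)$. There is a constant $C_\epsilon$, depending only on $\epsilon,\alpha,c_0,a_1,\ldots,a_4$, such that for both bootstrap methods
\begin{equation}\label{cover}
\big|\P(T_n\le q^*)-(1-\alpha)\big|\le C_\epsilon\,n^{-1+\epsilon}.
\end{equation}
Moreover, with probability at least $1-C_\epsilon/n$,
\begin{equation}\label{kol}
\sup_{y\in\R}\big|F^*(y)-\P(T_n\le y)\big|\le C_\epsilon\,n^{-1/2+\epsilon}.
\end{equation}
\end{theorem}

The rate in \eqref{kol} reflects the error made in estimating $\cC$. That error enters $q^*$ through a centered linear statistic, and its first-order effect on the coverage cancels by symmetry. This is why \eqref{cover} is smaller than \eqref{kol}.

\medskip\noindent{\bf 4.2 Covariance operators}\smallskip

Let $X_1,\ldots,X_n$ be independent copies of a centered random element $X=\sum_j\sqrt{\lambda_j}\,\zeta_je_j$ of $\HH$. Here $(\lambda_j,e_j)$ are the eigenelements of $\Sigma=\E(X\otimes X)$ and the $\zeta_j$ are the standardized scores. Put $\widehat\Sigma=n^{-1}\sum_iX_i\otimes X_i$. Suppose that, for constants $c,\nu>0$ and $\beta>1/2$:
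\begin{itemize}
\item[(B.1)] $(\E|\zeta_j|^p)^{1/p}\le c\,p^\nu$ for all $j$ and all $p\ge2$.
\item[(B.2)] $c^{-1}j^{-2\beta}\le\lambda_j\le c\,j^{-2\beta}$ for all $j$.
\item[(B.3)] $\var\big(\sum_{i,j\le d}u_{ij}\zeta_i\zeta_j\big)\ge c^{-1}\sum_{i,j\le d}u_{ij}^2$ for every $d$ and every symmetric array $(u_{ij})$.
\end{itemize}
These are the conditions of Lopes (2022), without the upper bound that he also imposes on the variance in (B.3). Condition (B.3) holds for independent scores with $\inf_j\var(\zeta_j^2)>0$, and in particular for Gaussian data.

\begin{corollary}
Under (B.1)--(B.3) and (A.4), Theorems 1 and 2 apply to $T_n=\sqrt n\,\|\widehat\Sigma-\Sigma\|$. In particular, for every $\epsilon>0$,
\[
\P\Big(\big|\langle v,(\widehat\Sigma-\Sigma)v\rangle\big|\le q^*/\sqrt n\ \text{ for all unit vectors }v\Big)=1-\alpha+\mathcal O(n^{-1+\epsilon}).
\]
\end{corollary}

\noindent{\it Proof.} Take $\xi=X\otimes X-\Sigma$. Minkowski's inequality applied to $\|X\|^2=\sum_j\lambda_j\zeta_j^2$ gives (A.1). Together with the Cauchy--Schwarz inequality it gives
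\[
\E|(I-P_d)\xi|^2\le\E\big(\|(I-P_d)X\|^2\|X\|^2\big)=\mathcal O\Big(\sum_{j>d}\lambda_j\Big)=\mathcal O(d^{1-2\beta}),
\]
which is (A.2). By (B.3), $\var\langle u,\xi\rangle\ge c^{-1}\sum_{i,j}\lambda_i\lambda_ju_{ij}^2$ when $u$ has finitely many nonzero entries, hence for all $u\in\Sy$ by continuity. This gives (A.3) with $a_3=4\beta$. $\square$

\head{5. Discussion}

In large dimension, Gaussian and bootstrap calibrations of the operator norm are second-order accurate up to a factor $n^\epsilon$. The decay of the spectrum affects the constants but not the exponent. Those constants are not explicit and may be very large, so the theorems do not say at which sample size the improvement becomes visible.

Several points remain open. We have not removed the factor $n^\epsilon$, as Bentkus and G\"otze (1997) did for the Hilbert norm. The lower bound in Remark 1 concerns Theorem 1 for general sums, and we have not proved one for sample covariances or for the bootstrap. Finally, it would be useful to replace (A.2) and (A.3) by a condition on the effective rank, as suggested by Lopes (2022).

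\head{A. Proof of Theorem 1}

We split the sample into batches and condition on all but one or two of them. A Schur complement then turns the event $\{T_n\le y\}$ into a matrix inequality for a polynomial in the remaining summands (Section A.2). The quadratic part of this polynomial has high rank, so its characteristic function is tiny up to frequencies almost $n$ (Section A.3). This lets us replace the indicator of the event by a smooth function (Section A.4). For smooth functions, the term of order $n^{-1/2}$ is odd and cancels (Section A.5).

Three devices are classical. The symmetrization inequality in Section A.3 is that of G\"otze (1979). Expanding the exponential of a small remainder, and conditioning on the few summands in each term, is standard for symmetric statistics (e.g.\ Bentkus, G\"otze and van Zwet, 1997). The product expansion in Section A.5 goes back to Bergstr\"om (1951).

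\medskip\noindent{\bf A.1 Conventions and parameters}\smallskip

Fix a small $\kappa\in(0,1/100)$ and let $n$ be large. The letter $C$ denotes absolute constants, and $\Lambda$ denotes powers of $\log n$. Both may change from line to line. The exponent in $\Lambda$ and the constants in $\mathcal O(\cdot)$ may depend on $\kappa$ and on the constants in the assumptions. An event holds {\it with overwhelming probability} (w.o.p.) if its complement has probability $\mathcal O(n^{-p})$ for every $p$, uniformly in the parameters involved. We write $\|\cdot\|_p$ for $L^p$ norms.

For independent centered $Y_1,\ldots,Y_m$ in a Hilbert space, we use two inequalities of Pinelis (1994):
\begin{align}
\P\Big(\Big|\sum_iY_i\Big|>t\Big)&\le2\exp\Big(-\frac{t^2}{2m\ell^2}\Big)\qquad\text{if all }|Y_i|\le\ell,\label{hoeff}\\
\Big\|\sum_iY_i\Big\|_p&\le C\sqrt p\,\Big(\sum_i\E|Y_i|^2\Big)^{1/2}+Cp\,\big\|\max_i|Y_i|\big\|_p\qquad(p\ge2).\label{rosen}
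\end{align}
With $p=(\log n)^2$ and Markov's inequality, \eqref{rosen} gives bounds that hold w.o.p.

It is convenient to let the threshold be random too. Put $\V=\Sy\times\R$, with Hilbert norm $|\cdot|$, identify $u\in\Sy$ with $(u,0)$, and let
\[
\cA=\{(u,l)\in\V:\|u\|\le l\},\qquad\cC_0=\cC\oplus0.
\]
A centered random element $z=(\xi',\rho)$ of $\V$ is called {\it regular} if, for all $p\ge2$ and $j\le n$,
\[
\|z\|_p\le(p\log n)^c,\qquad\|\cov z-\cC_0\|\le cn^{-1/3},\qquad\E|(I-P_j)\xi'|^2\le c\,(j^{-a_2}+n^{-1/3}).
\]
Here $c$ is a constant, taken large enough to cover the finitely many families of laws used below. In particular $\xi$ and $G$ are regular.

Let $\omega_j=c_0^{-1}j^{-a_3}$, $d_0=\lceil2\log n\rceil$ and $y_0=e^{-1}\omega_{d_0}^{1/2}$. By (A.3), the first $d_0$ diagonal entries of $G$ have a joint density at most $(2\pi\omega_{d_0})^{-d_0/2}$. Therefore
\begin{equation}\label{small}
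F(y_0)\le e^{-d_0}\le n^{-2}.
\end{equation}

Consider $n^{-1/2}$ times a sum of at most $n$ independent regular elements, and let $w$ be its component in $\Sy$. By \eqref{rosen} there is a power $L$ of $\log n$ such that $|w|\le L$ w.o.p. Define successively
\[
k_0=\lceil16L^2/y_0^2\rceil,\quad D=\lceil20/\kappa\rceil,\quad K=10Dk_0^2+20,\quad K_1=\lceil8K/\kappa\rceil,\quad r=\lceil40DK_1/\kappa\rceil.
\]
Finally, choose an integer $d$ with $r+k_0\le d\le\Lambda$, so large that $\|(I-P_d)w\|\le y_0/40$ w.o.p. This is possible by \eqref{rosen}, and $d\le\dim\HH$ by (A.4). Thus $D$ is a constant and the other parameters are at most $\Lambda$. We call $(w,y)\in\V$ {\it good} if
\[
|w|\le L,\qquad\|(I-P_d)w\|\le y_0/40,\qquad y\ge y_0/2.
\]

\medskip\noindent{\bf A.2 Reduction to a matrix polynomial}\smallskip

Fix a good point $(w,y)$. For $\sigma=\pm1$ let $E_\sigma$ be the spectral subspace of $\sigma w$ for $[y/2,\infty)$. Then $k=\dim E_++\dim E_-\le4|w|^2/y^2\le k_0$. Suppose for now that $k\ge1$, so that $y\le2L$.

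Let $\M$ be the Euclidean space of block-diagonal symmetric operators $\theta_+\oplus\theta_-$ on $E_+\oplus E_-$, with the Hilbert--Schmidt norm. Its dimension $N$ is at most $k_0^2$. We write $\lambda(\cdot)$ for the largest eigenvalue on $\M$.

\begin{lemma}\label{lem1}
There is a polynomial map $W:\V\to\M$ of degree at most $D$ with the following properties.
\begin{itemize}
\item[(a)] $\|\nabla^jW(x)\|\le\Lambda(1+|x|)^D$ for all $j\ge0$ and $x\in\V$.
\item[(b)] Let $|x|\le3n^{-\kappa/2}$. If $\lambda(W(x))\le-n^{-5}$ then $(w,y)+x\in\cA$. If $(w,y)+x\in\cA$ then $\lambda(W(x))\le n^{-5}$.
\item[(c)] Let $|x|\le3n^{-\kappa/2}$ and $\theta\in\M$, and let $\cQ$ be the Hessian of $\langle\theta,W\rangle$ at $x$. If $\cC'$ is a covariance operator on $\V$ with $\|\cC'-\cC_0\|\le n^{-1/4}$, then $\cC'^{1/2}\cQ\,\cC'^{1/2}$ has at least $r$ eigenvalues of modulus at least $\|\theta\|/\Lambda$.
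\end{itemize}
\end{lemma}

\noindent{\it Proof.} Let $\pi_\sigma$ be the projection onto $E_\sigma$. Let $R_\sigma$ be the inverse of $yI-\sigma w$ on $E_\sigma^\perp$, extended by zero, so that $\|R_\sigma\|\le2/y$. For $x=(u,l)$ put $x_\sigma=\sigma u-lI$. Define $W=W_+\oplus W_-$ by
\[
W_\sigma(x)=\pi_\sigma\Big(\sigma w-yI+\sum_{j=0}^{D-1}x_\sigma(R_\sigma x_\sigma)^j\Big)\pi_\sigma .
\]
Then (a) is clear.

We have $(w,y)+x\in\cA$ if and only if $yI-\sigma w-x_\sigma\succeq0$ for both signs. If $|x|\le3n^{-\kappa/2}$, then $\|R_\sigma\|\|x_\sigma\|\le n^{-\kappa/3}$ and the compression of this operator to $E_\sigma^\perp$ is positive definite. Its Schur complement on $E_\sigma$ is $-W_\sigma(x)$ with the sum extended to infinity. The omitted terms have total norm at most $n^{-\kappa D/3}\le n^{-5}$, which proves (b).

For (c), put $t=\|\theta\|$ and let $\cQ_0$ be the Hessian at $0$. For $u\in\Sy$,
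\[
\tfrac12\cQ_0(u,u)=\sum_{\sigma}\tr\big(\theta_\sigma\,\pi_\sigma uR_\sigma u\,\pi_\sigma\big).
\]
Choose a sign $\sigma$ and a unit eigenvector $v\in E_\sigma$ of $\theta_\sigma$ whose eigenvalue has modulus $t$. Put $v'=P_dv$. We can write $v=wv_1$ with $\|v_1\|\le2/y$, so
\[
\|v-v'\|\le(2/y)\|(I-P_d)w\|\le1/10.
\]
Extending $\theta_\pm$ by zero, we get $|\langle v',\theta_\sigma v'\rangle|\ge0.79\,t$ and $|\langle v',\theta_{-\sigma}v'\rangle|\le0.01\,t$.

Let $\phi$ range over the vectors in the range of $P_d$ that are orthogonal to $E_+\oplus E_-$. They form a space of dimension at least $d-k\ge r$ and are orthogonal to $v'$. For $u=v'\otimes\phi+\phi\otimes v'$ we have $|u|^2\le2\|\phi\|^2$ and
\[
\tfrac12\cQ_0(u,u)=\langle v',\theta_+v'\rangle\langle\phi,R_+\phi\rangle+\langle v',\theta_-v'\rangle\langle\phi,R_-\phi\rangle .
\]
As $\phi$ lies in the spectral subspace of $w$ for $(-y/2,y/2)$, both $\langle\phi,R_\pm\phi\rangle$ are between $2\|\phi\|^2/(3y)$ and $2\|\phi\|^2/y$. Hence $\cQ_0$ has constant sign on these operators $u$, and
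\[
|\cQ_0(u,u)|\ge t\|\phi\|^2/y\ge t|u|^2/(4L).
\]

Let $\Pi$ be the projection $(u,l)\mapsto(P_duP_d,0)$. By the min-max principle, the $r$th singular value of $\Pi\cQ_0\Pi$ is at least $t/(4L)$. By (A.3), $\cC_0\succeq\omega_d\Pi$, so $\omega_d^{1/2}\Pi=\cC_0^{1/2}O$ for some contraction $O$ (Douglas, 1966). The $r$th singular value of $\cC_0^{1/2}\cQ_0\cC_0^{1/2}$ is therefore at least $\omega_dt/(4L)\ge t/\Lambda$.

Finally, $\|\cQ_0\|\le\Lambda t$ and $\|\cQ-\cQ_0\|\le\Lambda tn^{-\kappa/2}$ by (a). Also $\|\cC'^{1/2}-\cC_0^{1/2}\|\le n^{-1/8}$, by operator monotonicity of the square root. These perturbations change the singular values by at most $\Lambda tn^{-\kappa/2}$, and (c) follows. $\square$

\medskip\noindent{\bf A.3 A bound on the characteristic function}\smallskip

A {\it batch with normalization $M$} is a sum
\[
U=M^{-1/2}\sum_{i=1}^mz_i,\qquad n\le M\le n^4,\quad n^{-2\kappa}M\le m\le3n^{-2\kappa}M,
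\]
of independent, identically distributed, centered elements of $\V$.

\begin{lemma}\label{lem2}
Let $U$ be a batch whose summands satisfy $|z_i|\le\Lambda$ and have covariance $\cC'$, where $\|\cC'-\cC_0\|\le n^{-1/4}$. If $|x|\le2n^{-\kappa/2}$ and $n^{4\kappa}\le\|\theta\|\le Mn^{-2\kappa}$, then
\[
\big|\E\exp\big(i\langle\theta,W(x+U)\rangle\big)\big|\le n^{-K}.
\]
\end{lemma}

\noindent{\it Proof.} Put $t=\|\theta\|$ and $b=\lceil Mn^\kappa/t\rceil$. Then $n^{3\kappa}\le b\le m/2$, and
\begin{equation}\label{scales}
\frac{tb}M\ge n^\kappa,\qquad\frac{t\sqrt b}M\le2n^{-\kappa/2},\qquad t\Big(\frac bM\Big)^{3/2}\le3n^{-\kappa/2}.
\end{equation}
Set aside two groups of $b$ summands, and let $Z$ be their contribution to $U$. Condition on the other summands. By \eqref{hoeff}, the point $x_0=x+U-Z$ satisfies $|x_0|\le3n^{-\kappa/2}$ outside an event of probability at most $\exp(-n^{\kappa/2})$. We may assume that it does. Write
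\[
\langle\theta,W(x_0+Z)\rangle=\Phi(Z)+\cR(Z),
\]
where $\Phi$ is the Taylor polynomial of degree two, with Hessian $\cQ$. The remainder $\cR$ is a sum of homogeneous terms of degrees $3$ to $D$. These terms and $\cQ$ are given by multilinear forms of norm at most $\Lambda t$.

\smallskip{\it Step 1: expansion of the remainder.} By \eqref{rosen} and \eqref{scales}, $\|\cR(Z)\|_{K_1}\le\Lambda t(b/M)^{3/2}\le n^{-\kappa/4}$. Replacing $e^{i\cR}$ by $\sum_{j<K_1}(i\cR)^j/j!$ thus changes the expectation by at most $n^{-\kappa K_1/4}\le n^{-2K}$.

By multilinearity, $\cR(Z)$ is a sum of at most $D(2b)^D$ terms. Each depends on at most $D$ summands and is bounded by $\Lambda t$, and these bounds add up to at most $n^{5D}$. Hence the truncated series is a sum of terms, each depending on at most $DK_1\le b/2$ summands, whose bounds add up to at most $3n^{5DK_1}$.

In each term, condition on the summands involved. Let $Z_1$ and $Z_2$ be the contributions of the summands left in the two groups, of which there are at least $b/2$ in each. Then $\Phi(Z)=f_1(Z_1)+f_2(Z_2)+\cQ(Z_1,Z_2)$ for some real functions $f_1,f_2$. We claim that
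\begin{equation}\label{weyl}
\big|\E\exp i\big(f_1(Z_1)+f_2(Z_2)+\cQ(Z_1,Z_2)\big)\big|^2\le2n^{-\kappa r/2}.
\end{equation}
Given \eqref{weyl}, the truncated series contributes at most $6n^{5DK_1-\kappa r/4}\le n^{-2K}$, and the lemma follows.

\smallskip{\it Step 2: proof of \eqref{weyl}.} If a real variable satisfies $|Y|\le1/2$, then
\begin{equation}\label{cf}
|\E e^{iY}|\le\exp(-\var(Y)/3),
\end{equation}
because $\cos s\le1-s^2/3$ for $|s|\le1$. Let $Z_1'$ be an independent copy of $Z_1$ and put $\widetilde Z=Z_1-Z_1'$. By the Cauchy--Schwarz inequality, the left side of \eqref{weyl} is at most
\[
\E\,\big|\E\big(e^{i\cQ(\widetilde Z,Z_2)}\mid\widetilde Z\big)\big|.
\]
By \eqref{hoeff}, $|\widetilde Z|\le n^{\kappa/4}(b/M)^{1/2}$ outside an event of probability at most $\exp(-n^{\kappa/3})$. When this bound holds, \eqref{scales} gives $|M^{-1/2}\cQ(\widetilde Z,z_i)|\le1/2$. By \eqref{cf}, the inner modulus is then at most
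\[
\exp\big(-\gamma\,|\cC'^{1/2}\cQ\widetilde Z|^2\big),\qquad\gamma=b/(6M).
\]

Let $g$ be a standard Gaussian vector in the span of $r$ orthonormal eigenvectors provided by Lemma 1(c). Projecting onto this span and using the Gaussian characteristic function, we get
\[
\E\exp\big(-\gamma|\cC'^{1/2}\cQ\widetilde Z|^2\big)\le\E\exp\big(i\sqrt{2\gamma}\,\langle g,\cC'^{1/2}\cQ\widetilde Z\rangle\big)\le\E\,\big|\E(e^{iY}\mid g)\big|^{b},
\]
where $Y=(2\gamma/M)^{1/2}\langle g,\cC'^{1/2}\cQ z_1\rangle$. If $|g|\le n^{\kappa/4}$, then $|Y|\le1/2$ by \eqref{scales}. Moreover
\[
b\var(Y\mid g)=\frac{b^2}{3M^2}\,\big|\cC'^{1/2}\cQ\,\cC'^{1/2}g\big|^2\ge\frac{(tb/M)^2}{\Lambda}\,|g|^2\ge\frac32\,n^\kappa|g|^2 .
\]
By \eqref{cf}, the last expectation is at most
\[
\E e^{-n^\kappa|g|^2/2}+\P(|g|>n^{\kappa/4})\le n^{-\kappa r/2}+\exp(-n^{\kappa/3}).
\]
Since $r\le\Lambda$, the terms $\exp(-n^{\kappa/3})$ are negligible and \eqref{weyl} is proved. $\square$

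\medskip\noindent{\bf A.4 Replacing the indicator by a smooth function}\smallskip

We call a function $h$ on $\V$ {\it tame} if it is bounded by $\mathcal O(1)$ and
\[
\|\nabla^jh(x)\|\le n^{C\kappa}(1+|x|)^{6D}\qquad(1\le j\le6,\ x\in\V).
\]

\begin{lemma}\label{lem3}
For each good point $(w,y)$ and each $M\in[n,n^4]$ there is a tame function $h$ with the following property. For every batch $U$ of regular summands with normalization $M$, and every $|x|\le n^{-\kappa/2}$,
\[
\big|\P\big((w,y)+x+U\in\cA\big)-\E h(x+U)\big|\le n^{10\kappa}/M.
\]
\end{lemma}

\noindent{\it Proof.} We have $|U|\le n^{-\kappa/2}$ w.o.p. If $k=0$, the event therefore holds w.o.p.\ and we take $h=1$. Suppose that $k\ge1$.

Let $H_s$ be convolution on $\M$ with the law $N(0,s^2I)$, and let $\chi$ be the indicator of $\{\lambda\le0\}$. Put
\[
s=n^{3\kappa}/M,\qquad\eta=n^{-6\kappa},\qquad j_0=\lceil5/\kappa\rceil,\qquad h=\Big(\big(I-(I-H_\eta)^{j_0}\big)H_s\chi\Big)\circ W.
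\]
The outer function is a linear combination, with bounded coefficients, of the functions $H_\eta^jH_s\chi$ for $1\le j\le j_0$. Its derivatives of order $j$ are thus $\mathcal O(\eta^{-j})$, whatever the dimension $N$. By Lemma 1(a), $h$ is tame.

Each summand is bounded by $\Lambda$ w.o.p. We condition on these bounds, recenter the summands and absorb their mean into $x$. This changes both terms in the lemma by $\mathcal O(n^{-10})$, and the hypotheses of Lemma 2 now hold. Let $\Upsilon$ be an independent standard Gaussian vector in $\M$, and let $\mu$ be the density of $W(x+U)+s\Upsilon$. Fix orthonormal coordinates on $\M$.

\smallskip{\it Step 1: $\mu$ has almost no high frequencies.} Let $V$ be a fixed Schwartz function on $\R$ whose Fourier transform equals $1$ on $[-1,1]$. Let $V_j$ be convolution in the $j$th coordinate with $n^{5\kappa}V(n^{5\kappa}\cdot)$. We show that
\begin{equation}\label{band}
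\|\mu-V_j\mu\|_1=\mathcal O(n^{-10})\qquad(1\le j\le N).
\end{equation}
The Fourier transform of $\mu-V_j\mu$ vanishes unless $|\theta_j|\ge n^{5\kappa}$, and then $\|\theta\|\ge|\theta|/\sqrt k\ge n^{4\kappa}$. Where $\|\theta\|\le Mn^{-2\kappa}$, Lemma 2 gives $|\widehat\mu(\theta)|\le n^{-K}e^{-s^2|\theta|^2/2}$. Elsewhere $s|\theta|\ge n^\kappa$, so $|\widehat\mu(\theta)|\le e^{-n^{2\kappa}/4}e^{-s^2|\theta|^2/4}$. Fourier inversion yields
\[
\sup|\mu-V_j\mu|=\mathcal O(n^{5N-K}).
\]
By the choice of $K$, the integral of $|\mu-V_j\mu|$ over the cube $[-n^{5D},n^{5D}]^N$ is $\mathcal O(n^{-10})$. Since $|W(x+U)|\le n^{4D}$ always, the integral outside the cube is also $\mathcal O(n^{-10})$, by the decay of $V$ and of the Gaussian density. This proves \eqref{band}.

\smallskip{\it Step 2: two consequences.} A translation by $a$ in coordinate $j$ changes $V_j\mu$ by $\mathcal O(n^{5\kappa}|a|)$ in $L^1$. Translating one coordinate at a time, we deduce from \eqref{band} that
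\begin{equation}\label{transl}
\|\mu(\cdot-aI)-\mu\|_1\le\Lambda\big(n^{5\kappa}|a|+n^{-10}\big)\qquad(a\in\R).
\end{equation}
Next, write $H_\eta=H^{(1)}\cdots H^{(N)}$ as a product of convolutions in single coordinates. Then
\[
I-H_\eta=\sum_{j=1}^NH^{(1)}\cdots H^{(j-1)}(I-H^{(j)}).
\]
So $\|(I-H_\eta)^{j_0}\mu\|_1$ is at most $N^{j_0}$ times the largest norm $\|\prod_{l\le j_0}(I-H^{(i_l)})\mu\|_1$. In this norm we may replace $\mu$ by $\prod_lV_{i_l}\mu$, at a cost $\mathcal O(n^{-10})$. Each operator $(I-H^{(i)})V_i$ has norm $\mathcal O(\eta^2n^{10\kappa})=\mathcal O(n^{-2\kappa})$ on $L^1$. Hence $\|(I-H_\eta)^{j_0}\mu\|_1\le\Lambda n^{-10}$, and
\begin{equation}\label{rich}
\Big|\E h(x+U)-\int\chi\mu\Big|\le\Lambda n^{-10}.
\end{equation}

\smallskip{\it Step 3: conclusion.} Put $a=sn^\kappa$, so that $a\ge2n^{-5}$. We have $|s\Upsilon|\le a/2$ and $|x+U|\le3n^{-\kappa/2}$ w.o.p. By Lemma 1(b), $\P((w,y)+x+U\in\cA)$ lies, up to $\mathcal O(n^{-10})$, between the two numbers
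\[
\P\big(\lambda(W(x+U)+s\Upsilon)\le\pm a\big).
\]
By \eqref{transl}, both are within $\Lambda n^{9\kappa}/M$ of $\int\chi\mu$. Together with \eqref{rich}, this proves the lemma. $\square$

\medskip\noindent{\bf A.5 Cancellation of the first-order term}\smallskip

The next result allows a small random shift of the threshold, which is needed for the bootstrap.

\begin{proposition}\label{prop}
Let $(\xi_i',\rho_i)$, $1\le i\le n$, be independent copies of a regular element $z=(\xi',\rho)$ with $|\rho|\le\delta\le n^{-2/5}$. Let $G'$ be a centered Gaussian element with the covariance of $\xi'$. Then for all $y\ge y_0$,
\[
\Big|\P\Big(\Big\|n^{-1/2}\sum_i\xi_i'\Big\|\le y+n^{-1/2}\sum_i\rho_i\Big)-\P(\|G'\|\le y)\Big|\le n^{C\kappa}\varepsilon_n^2,\qquad\varepsilon_n=n^{-1/2}+\delta.
\]
\end{proposition}

\noindent{\it Proof.} The elements $z^-=(-\xi',\rho)$ and $z^0=(G',0)$ are also regular. Define $\mathsf af(x)=\E f(x+z/\sqrt n)$, and define $\mathsf a^-$ and $\mathsf g$ in the same way from $z^-$ and $z^0$. These operators commute.

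Divide $n$ into $J=\lfloor n^{2\kappa}/2\rfloor$ nearly equal integers $m_j$, and put $A_j=\mathsf a^{m_j}$, $A_j^-=(\mathsf a^-)^{m_j}$ and $\Gamma_j=\mathsf g^{m_j}$. Each of these averages over a batch with normalization $n$. We must bound $(\prod_jA_j-\prod_j\Gamma_j)1_\cA$ at the point $(0,y)$. Telescoping twice gives
\begin{equation}\label{berg}
\prod_jA_j-\prod_j\Gamma_j=\sum_j(A_j-\Gamma_j)\prod_{l\ne j}\Gamma_l+\sum_{i<j}(A_i-\Gamma_i)(A_j-\Gamma_j)\prod_{l<i}A_l\prod_{l>i,\,l\ne j}\Gamma_l .
\end{equation}

The reflection $(u,l)\mapsto(-u,l)$ preserves $\cA$, the point $(0,y)$ and the law of $z^0$, and it exchanges $z$ and $z^-$. In the first sum of \eqref{berg} we may therefore replace $A_j-\Gamma_j$ by $\frac12(A_j+A_j^--2\Gamma_j)$. Every term then has the form $\E[(B1_\cA)(v)]$, where
\[
B=\tfrac12(A_j+A_j^--2\Gamma_j)\qquad\text{or}\qquad B=(A_i-\Gamma_i)(A_j-\Gamma_j),
\]
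and $v$ is $(0,y)$ plus the sum of the other batches. The point $v$ is good w.o.p.

Fix a good $v$ and let $h$ be given by Lemma 3 with $M=n$. Apply that lemma to each term in the expansion of $B$. For the second type of $B$, condition on batch $i$, which has norm at most $n^{-\kappa/2}$ w.o.p. The function $h$ is the same for all terms, so
\[
(B1_\cA)(v)=(Bh)(0)+\mathcal O(n^{-1+10\kappa}).
\]

It remains to bound $(Bh)(0)$ by Taylor's formula. The elements $z$, $z^-$ and $z^0$ are centered. Their second moments, tested against a bilinear form of norm one, differ by at most $\Lambda\delta$. An expansion with third-order remainder shows that $\mathsf a-\mathsf g$ and $\mathsf a^--\mathsf g$ each produce a factor $\Lambda\varepsilon_n/n$ and use three derivatives.

Now average $z$ and $z^-$. The second moments of this mixture differ from those of $z^0$ by at most $\delta^2$. Its third moments are at most $\Lambda\delta$, because each remaining term contains a factor $\rho$, and those of $z^0$ vanish. An expansion with fourth-order remainder shows that $\mathsf a+\mathsf a^--2\mathsf g$ produces a factor $\Lambda\varepsilon_n^2/n$.

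As $h$ is tame, we obtain for all $x$
\begin{align*}
|(\mathsf a+\mathsf a^--2\mathsf g)h(x)|&\le n^{-1+C\kappa}\varepsilon_n^2(1+|x|)^{6D},\\
|(\mathsf a-\mathsf g)^2h(x)|+|(\mathsf a^--\mathsf g)^2h(x)|&\le n^{-2+C\kappa}\varepsilon_n^2(1+|x|)^{6D}.
\end{align*}
Further averaging by $\mathsf a$, $\mathsf a^-$ or $\mathsf g$, at most $n$ times, costs a factor $\Lambda$ by \eqref{rosen}.

Apply identity \eqref{berg} to the single summands within batch $j$. It expresses $A_j+A_j^--2\Gamma_j$ through $m_j$ terms with the factor $\mathsf a+\mathsf a^--2\mathsf g$ and at most $m_j^2$ terms with a factor $(\mathsf a-\mathsf g)^2$ or $(\mathsf a^--\mathsf g)^2$. Similarly, $(A_i-\Gamma_i)(A_j-\Gamma_j)$ is a sum of $m_im_j$ terms with the factor $(\mathsf a-\mathsf g)^2$. In both cases $|(Bh)(0)|\le n^{C\kappa}\varepsilon_n^2$. Since \eqref{berg} has at most $J^2\le n^{4\kappa}$ terms, the proposition follows. $\square$

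\medskip
Taking $z=(\xi,0)$ gives $|\P(T_n\le y)-F(y)|\le n^{-1+C\kappa}$ for $y\ge y_0$. For $y<y_0$, both probabilities are at most $n^{-2}+n^{-1+C\kappa}$ by monotonicity and \eqref{small}. Since $C$ is absolute, we can choose $\kappa$ with $C\kappa\le\epsilon$. This proves Theorem 1.

\head{B. Proof of Theorem 2}

We show that $q^*$ is a constant plus a centered linear statistic, up to an error $n^{-1+C\kappa}$, and then apply Proposition 1. Constants in $\mathcal O(\cdot)$ may now depend on $\alpha$. We first record that Gaussian probabilities of balls are smooth in the center and the radius.

\begin{lemma}\label{lem4}
Let $G'$ be a regular Gaussian element of $\Sy$ and let $y\ge y_0$. There is a tame function $f$ such that
\[
\big|\P(\|G'+u\|\le y+l)-f(u,l)\big|\le n^{-3}\qquad\text{whenever }|(u,l)|\le n^{-\kappa/2}.
\]
\end{lemma}

\noindent{\it Proof.} Take $M=n^4$ and $m=\lceil n^{4-2\kappa}\rceil$. In law $G'=w+U$, where $U$ is a batch of $m$ copies of $G'$ with normalization $M$, and $w$ is an independent copy of $(1-m/M)^{1/2}G'$. The point $(w,y)$ is good w.o.p. With $h_{w,y}$ from Lemma 3, take $f(x)=\E[1\{(w,y)\text{ is good}\}\,h_{w,y}(x+U)]$. $\square$

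\medskip\noindent{\bf B.1 Linearization of the bootstrap distribution}\smallskip

By \eqref{rosen}, the following hold w.o.p., the last one for all $j\le n$:
\begin{gather*}
\max_i|\xi_i|\le\Lambda,\qquad|\bar\xi|\le\Lambda n^{-1/2},\qquad\Big\|n^{-1}\sum_i\xi_i\otimes\xi_i-\cC\Big\|\le n^{-1/3},\\
n^{-1}\sum_i|(I-P_j)\xi_i|^2\le c_0j^{-a_2}+n^{-1/3}.
\end{gather*}
On this event, and given the sample, $\xi_1^*-\bar\xi$ is regular. So are the Gaussian elements $\widehat G=n^{-1/2}\sum_ig_i(\xi_i-\bar\xi)$ and $n^{-1/2}\sum_ig_i\xi_i$, the latter also with two terms removed. Define
\[
\Psi_y=\P\Big(\Big\|n^{-1/2}\sum_ig_i\xi_i\Big\|\le y\ \Big|\ \xi_1,\ldots,\xi_n\Big).
\]

For Efron's bootstrap, Proposition 1 shows that $F^*(y)$ is within $n^{-1+C\kappa}$ of the conditional probability that $\|\widehat G\|\le y$. For the multiplier bootstrap the two are equal. Given the sample, $n^{-1/2}\sum_ig_i\xi_i$ has the law of $\widehat G+g_0\bar\xi$, where $g_0$ is another independent $N(0,1)$ variable. By Lemma 4 and a second-order expansion, adding $g_0\bar\xi$ changes the probability by at most $n^{-1+C\kappa}$. We also apply Proposition 1 to the regular element $g_1\xi_1$, whose covariance is $\cC$. Altogether, for all $y\ge y_0$,
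\begin{equation}\label{psi}
|F^*(y)-\Psi_y|\le n^{-1+C\kappa}\ \text{ w.o.p.},\qquad|\E\Psi_y-F(y)|\le n^{-1+C\kappa}.
\end{equation}

Let $\Delta_i$ subtract from a function of the sample its value when $\xi_i$ is replaced by an independent copy. Fix $i\ne j$, $y\ge y_0$ and $|l|\le n^{-1/3}$. Lemma 4, applied to the sum without terms $i$ and $j$, gives w.o.p.
\[
\Psi_{y+l}=\E_g\,f\big(n^{-1/2}(g_i\xi_i+g_j\xi_j),\,l\big)+\mathcal O(n^{-3}).
\]
Here $\E_g$ integrates over $g_i$ and $g_j$, and the tame function $f$ does not depend on $\xi_i$, $\xi_j$ or $l$. Because $g_i$ and $g_j$ are centered, Taylor's formula shows that each of $\Delta_i,\Delta_j$ produces a factor $\Lambda/n$. As $0\le\Psi\le1$, for every fixed $p$ we get
\begin{gather*}
\|\Delta_i\Psi_y\|_p\le n^{-1+C\kappa},\qquad\|\Delta_i\Delta_j\Psi_y\|_p\le n^{-2+C\kappa},\\
\|\Delta_i(\Psi_{y+l}-\Psi_y)\|_p\le n^{-1+C\kappa}|l|+\mathcal O(n^{-3}).
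\end{gather*}

Put $\psi_y(\xi_j)=\E(\Delta_j\Psi_y\mid\xi_j)$, which is centered. We have the martingale decompositions
\begin{gather*}
\Psi_y-\E\Psi_y=\sum_j\E(\Delta_j\Psi_y\mid\xi_1,\ldots,\xi_j),\\
\E(\Delta_j\Psi_y\mid\xi_1,\ldots,\xi_j)-\psi_y(\xi_j)=\sum_{i<j}\E(\Delta_i\Delta_j\Psi_y\mid\xi_1,\ldots,\xi_i,\xi_j).
\end{gather*}
For martingale differences $Y_j$ and $p\ge2$, the inequality of Burkholder (1973) gives $\|\sum_jY_j\|_p^2\le C_p\sum_j\|Y_j\|_p^2$. We apply it once for the first two bounds below and twice for the third. Since $p$ is arbitrary, Markov's inequality then shows that w.o.p.
\begin{align}
|\Psi_y-\E\Psi_y|&\le n^{-1/2+C\kappa},\label{b1}\\
|\Psi_{y+l}-\Psi_y-\E(\Psi_{y+l}-\Psi_y)|&\le n^{C\kappa}(l^2+n^{-1}),\label{b2}\\
\Big|\Psi_y-\E\Psi_y-\sum_j\psi_y(\xi_j)\Big|&\le n^{-1+C\kappa}.\label{b3}
\end{align}

By Lemma 4, $F$ varies by at most $n^{-1+C\kappa}$ on each interval of length $1/n$ in $[y_0,\infty)$. Apply \eqref{psi} and \eqref{b1} on a grid of mesh $1/n$ in $[y_0,L]$. Monotonicity, \eqref{small} and $1-F(L)=\mathcal O(n^{-1})$ then give $\sup_y|F^*(y)-F(y)|\le n^{-1/2+C\kappa}$ w.o.p. With Theorem 1, this proves \eqref{kol}.

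\medskip\noindent{\bf B.2 The coverage probability}\smallskip

The function $F$ is continuous, being the distribution function of the norm of a nonzero centered Gaussian element. Choose $q$ with $F(q)=1-\alpha$. By \eqref{small} and Lemma 4, $q\ge y_0+n^{-1/3}$, and there is a number $f_1$ with $|f_1|\le n^{C\kappa}$ such that
\begin{equation}\label{slope}
F(q+l)=1-\alpha+f_1l+\mathcal O(n^{C\kappa}l^2+n^{-3})\qquad(|l|\le n^{-1/3}).
\end{equation}
Let $\Phi_0$ be the standard normal distribution function. The Gaussian isoperimetric inequality (Borell, 1975) gives
\[
F(q+l)\ge\Phi_0\big(\Phi_0^{-1}(1-\alpha)+l\,\|\cC\|^{-1/2}\big)\qquad(l>0).
\]
Since $\|\cC\|$ is bounded by (A.1), the choice $l=n^{-1/2}$ shows that $f_1$ is bounded below by a positive constant.

We have $|\psi_q(\xi)|\le1$ always and $|\psi_q(\xi)|\le n^{-1+C\kappa}$ w.o.p. Truncating at the latter level and recentering gives a centered function $\psi$ with $|\psi|\le n^{-1+C\kappa}$ and $\sum_j\psi(\xi_j)=\sum_j\psi_q(\xi_j)+\mathcal O(n^{-3})$ w.o.p.

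Now combine \eqref{psi}, \eqref{b2}, \eqref{b3} and \eqref{slope} on a grid of mesh $1/n$, and use the monotonicity of $F^*$. We find that w.o.p., simultaneously for all $|l|\le n^{-1/3}$,
\[
F^*(q+l)=1-\alpha+f_1l+\sum_j\psi(\xi_j)+\mathcal O\big(n^{C\kappa}(l^2+n^{-1})\big).
\]
By \eqref{hoeff}, $|\sum_j\psi(\xi_j)|\le n^{-1/2+C\kappa}$ w.o.p. If $\kappa$ is small enough, we can evaluate the last display on both sides of $l=-\sum_j\psi(\xi_j)/f_1$. This shows that w.o.p.
\[
\Big|q^*-q-n^{-1/2}\sum_j\rho_j\Big|\le\tau,\qquad\text{where}\quad\rho_j=-\sqrt n\,\psi(\xi_j)/f_1,\quad\tau=n^{-1+C\kappa}.
\]
Up to $\mathcal O(n^{-2})$, the probability $\P(T_n\le q^*)$ therefore lies between the two numbers
\[
\P\Big(T_n\le q\pm\tau+n^{-1/2}\sum_j\rho_j\Big).
\]
The $\rho_j$ are centered and bounded by $\delta=n^{-1/2+C\kappa}\le n^{-2/5}$, so the pairs $(\xi_j,\rho_j)$ are regular. By Proposition 1 and \eqref{slope}, both numbers equal
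\[
F(q\pm\tau)+\mathcal O(n^{-1+C\kappa})=1-\alpha+\mathcal O(n^{-1+C\kappa}).
\]
Choosing $\kappa$ with $C\kappa\le\epsilon$ proves \eqref{cover}. $\square$

\head{References}
\begin{description}
\item Bentkus, V. and G\"otze, F. (1997). Uniform rates of convergence in the CLT for quadratic forms in multidimensional spaces. {\it Probab. Theory Related Fields} {\bf 109}, 367--416.
\item Bentkus, V., G\"otze, F. and van Zwet, W. R. (1997). An Edgeworth expansion for symmetric statistics. {\it Ann. Statist.} {\bf 25}, 851--896.
\item Bergstr\"om, H. (1951). On asymptotic expansions of probability functions. {\it Skand. Aktuarietidskr.} {\bf 34}, 1--34.
\item Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space. {\it Invent. Math.} {\bf 30}, 207--216.
\item Burkholder, D. L. (1973). Distribution function inequalities for martingales. {\it Ann. Probab.} {\bf 1}, 19--42.
\item Chakraborty, N. and Das, S. (2026). Berry--Esseen bounds and bootstrap approximations for the Hilbert-space norm of $U$-statistics. arXiv:2608.25463.
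\item Dauxois, J., Pousse, A. and Romain, Y. (1982). Asymptotic theory for the principal component analysis of a vector random function: some applications to statistical inference. {\it J. Multivariate Anal.} {\bf 12}, 136--154.
\item Douglas, R. G. (1966). On majorization, factorization, and range inclusion of operators on Hilbert space. {\it Proc. Amer. Math. Soc.} {\bf 17}, 413--415.
\item G\"otze, F. (1979). Asymptotic expansions for bivariate von Mises functionals. {\it Z. Wahrsch. Verw. Gebiete} {\bf 50}, 333--355.
\item G\"otze, F. (1986). On the rate of convergence in the central limit theorem in Banach spaces. {\it Ann. Probab.} {\bf 14}, 922--942.
\item G\"otze, F. (1989). Edgeworth expansions in functional limit theorems. {\it Ann. Probab.} {\bf 17}, 1602--1634.
\item Hall, P. (1992). The bootstrap and Edgeworth expansion. Springer, New York.
\item Han, F., Xu, S. and Zhou, W.-X. (2018). On Gaussian comparison inequality and its application to spectral analysis of large random matrices. {\it Bernoulli} {\bf 24}, 1787--1833.
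\item Jirak, M. and Wahl, M. (2022). Quantitative limit theorems and bootstrap approximations for empirical spectral projectors. arXiv:2208.12871.
\item Koltchinskii, V. and Lounici, K. (2017). Concentration inequalities and moment bounds for sample covariance operators. {\it Bernoulli} {\bf 23}, 110--133.
\item Lopes, M. E. (2022). Improved rates of bootstrap approximation for the operator norm: a coordinate-free approach. arXiv:2208.03050.
\item Lopes, M. E., Erichson, N. B. and Mahoney, M. W. (2023). Bootstrapping the operator norm in high dimensions: error estimation for covariance matrices and sketching. {\it Bernoulli} {\bf 29}, 428--450.
\item Pinelis, I. (1994). Optimum bounds for the distributions of martingales in Banach spaces. {\it Ann. Probab.} {\bf 22}, 1679--1706.
\item Rhee, W. and Talagrand, M. (1984). Bad rates of convergence for the central limit theorem in Hilbert space. {\it Ann. Probab.} {\bf 12}, 843--850.
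\item Yao, J. and Lopes, M. E. (2021). Rates of bootstrap approximation for eigenvalues in high-dimensional PCA. arXiv:2104.07328.
\end{description}

\end{document}
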